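\documentclass[reqno,11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,array}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PSU}{\operatorname{PSU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\PSp}{\operatorname{PSp}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}

\newtheorem{theorem}{Theorem}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
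\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Brauer's $k(B)$-Conjecture for the Prime $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $3$-block of a finite group with defect group $D$ contains at most $|D|$ irreducible characters. The proof uses the classification of finite simple groups and the recently announced proof of the blockwise Alperin weight conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and let $B$ be a $p$-block of $G$ with defect group $D$. We write $k(G)$ for the number of conjugacy classes of $G$ and $k(B)$ for the number of ordinary irreducible characters in $B$. Brauer's $k(B)$-conjecture \cite[Problem 20]{Br} asserts that $k(B)\le |D|$. Our main result is:

\begin{theorem}\label{t:main}
Let $B$ be a $3$-block of a finite group, with defect group $D$. Then $k(B)\le |D|$.
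\end{theorem}

The bound is attained, for example, by the principal $3$-block of $\PGL_2(3^n)$. The proof depends on the classification of finite simple groups. It also depends on the numerical blockwise Alperin weight conjecture, whose proof has been announced in the preprint \cite{OA}. That result enters only through Lemma \ref{l:awc}. In particular, it is not needed for the following special case, on which the general case rests.

\begin{theorem}\label{t:constrained}
Let $G$ be a finite group with $C_G(O_3(G))\le O_3(G)$. Then $k(G)\le |G|_3$.
\end{theorem}

This gives a form of the $k(GV)$-theorem with no coprimality assumption:

\begin{corol}
If $V$ is a finite faithful $\FF_3H$-module, then $k(V\rtimes H)\le |V|\,|H|_3$.
\end{corol}

Guralnick and Robinson \cite{GR2} bound the number of characters in $2$-blocks of positive defect of a simple group by the order of the centralizer of an involution. They use an elementary abelian subgroup meeting every class of involutions, and they show that the analogous subgroup need not exist for $p=3$. For blocks with a given defect group, Theorem \ref{t:main} supplies a bound of the same kind:

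\begin{corol}\label{c:cent}
Let $P$ be a $3$-subgroup of a finite group $G$. The $3$-blocks of $G$ with defect group $P$ together contain at most $|PC_G(P)|$ irreducible characters, and so at most $|C_G(z)|$ for each $z\in Z(P)$.
\end{corol}

Brauer and Feit \cite{BF} proved that $k(B)\le \frac14|D|^2+1$. For $p$-solvable groups, Nagao \cite{Na} reduced the conjecture to the $k(GV)$-problem, whose solution was completed in \cite{GMRS}. It is well known that this and the weight conjecture give the case of abelian defect groups. Many other special defect groups are treated in \cite{Sa}, and Malle \cite{Ma3} has studied quasi-simple groups. The $p$-constrained case was singled out as an open problem by Robinson \cite{Ro}; see \cite{GT,GuM} for related work on non-coprime actions. As noted in \cite{Mo}, the literature contains no reduction of the conjecture to simple groups.

We do not study modules in order to prove Theorem \ref{t:constrained}. Instead, we bound the class number of any group with an almost simple quotient by the class numbers of the preimages of $3'$-subgroups of that quotient. The inequality can be iterated, and it has enough room to pay for permutations of the simple factors. The idea of comparing $k(G)$ with class numbers of subgroups goes back to Robinson and Thompson; see \cite{MNR}.

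The other ingredient concerns quasi-simple groups. If $b$ is a block of a finite group $L$, let $\Lambda(b)$ be the stabilizer of $b$ in $\Aut(L)$, modulo those automorphisms which induce inner automorphisms of the block algebra. This is a section of $\Out(L)$.

\begin{theorem}\label{t:qs}
Let $L$ be a finite quasi-simple group and let $b$ be a $3$-block of $L$ with defect group $D\ne1$ and fusion system $\cF$. Suppose that $O_3(\cF)=1$. Then $k(b)k(X)\le |D|$ for every $3'$-subgroup $X$ of $\Lambda(b)$.
\end{theorem}

In the next three sections we prove Theorem \ref{t:constrained}. Sections 5 and 6 prove Theorem \ref{t:qs} for the various families of quasi-simple groups. In the last section we deduce Theorem \ref{t:main} and Corollary \ref{c:cent}. Where an inequality is checked against known lists of subgroups or blocks, we record the closest cases.

\section{Counting Conjugacy Classes}

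If $G$ acts on a finite set $\Omega$, put
$$
k(G,\Omega)=\sum_{\omega\in\Omega}\frac{k(G_\omega)}{|G:G_\omega|}=\frac1{|G|}\sum_{gh=hg}|\Omega^{\langle g,h\rangle}|.
$$
Thus $k(V\rtimes G)=k(G,\Irr(V))$ when $V$ is abelian. Let $H\le G$ and $N\lhd G$. By Gallagher \cite{Ga}, at most $k(G_\theta/N)$ irreducible characters of $G$ lie over $\theta\in\Irr(N)$, and
\begin{equation}\label{e:gal}
\frac{k(H)}{|G:H|}\le k(G)\le |G:H|\,k(H),\qquad k(G)\le k(G/N,\Irr(N))\le k(N)k(G/N).
\end{equation}

For $x\in G/N$, let $k_x$ be the number of $N$-classes in the coset $x$. It equals the number of $x$-stable classes of $N$. The number of commuting pairs in $x\times y$ is at most
\begin{equation}\label{e:pairs}
\sum_{h\in x}|C_N(h)|=|N|k_x\le |N|k(N).
\end{equation}
So if $|G/N|=g$ and $k_x\le c$ for all $x\neq1$, then
\begin{equation}\label{e:coset}
k(G)\le \bigl(k(N)+(g^2-1)c\bigr)/g .
\end{equation}
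Suppose that $N$ is normal of index $e$ in a finite reductive group $\bG^F$, and that $x$ acts as an element of $\bG^FF_0$, where $F$ is a power of the Steinberg endomorphism $F_0$. Then $k_x\le e\,k(\bG^{F_0})$ by Shintani descent \cite[\S2]{FG}.

We use the following known results.
\begin{itemize}
\item[(K1)] If $G$ is $p$-solvable and $O_{p'}(G)=1$, then $k(G)\le|G|_p$ \cite{Na,GMRS}.
\item[(K2)] If $T\le S_n$ and $n\ge4$, then $k(T)\le5^{(n-1)/3}$ \cite{GaM}. So $k(T)\le5^{n/3}$ for all $n$.
\item[(K3)] If $H\le \Gamma\mathrm{L}_1(q)$, then $k(\FF_q\rtimes H)\le q$, except that it may be $5$ when $q=4$ \cite{GuM}.
\item[(K4)] For every finite group, $k(G)^2\le|F(G)||G|$ \cite{GR1}.
\item[(K5)] If $A$ is almost simple, then $k(A)\le|A|^{0.41}$. If its socle is of Lie type over $\FF_q$, of untwisted rank $\rho$, then $k(A)\le100q^\rho$ \cite{FG}.
\end{itemize}
We also use the formulas and bounds in \cite{FG} for the class numbers of the individual families. They give in particular $k(H)\le q^n$ for $\SL_n(q)\le H\le\GL_n(q)$, and $k(\PGL_n(q))\le(q+2)q^{n-2}$.

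\section{Subgroups of Groups of Lie type}

Let $A$ be an almost simple group with socle $S$. For $X\le A$ put $\delta(X)=k(X)/|A:X|$, and let $\beta(A)$ be the largest value of $\delta(X)$ with $S\not\le X$. By \eqref{e:gal}, $\delta$ is increasing, and $\beta(A)\le|A:A'|\beta(A')$ whenever $S\le A'\lhd A$. To bound $\delta(X)$ we may replace $A$ by $XS$, and then $X$ by a core-free maximal subgroup $Y$. We write $m=|A:Y|$.

In this section $S$ is of Lie type over $\FF_q$, with $q=r^f$, of twisted rank $\ell$ and untwisted rank $\rho$. We say that $A$ has no graph automorphisms if it lies in the group generated by the inner, diagonal and field automorphisms. This always holds for twisted groups.

\begin{prop}\label{p:beta}
Suppose that $r\ne3$, and that $q\ge4$ or $S=\PSL_n(2)$ with $n\ge5$.
\begin{itemize}
\item[(i)] If $A$ has no graph automorphisms, then $\beta(A)\le2^\ell-1$. If moreover $S=\Sp_4(2^f)$, then $\beta(A)\le2$.
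\item[(ii)] If $S=\PSL_n(q)$ with $n\ge3$ and $(n,q)\ne(3,4)$, then $\beta(A)\le3$.
\end{itemize}
\end{prop}

\subsection{Non-parabolic Subgroups}

\begin{lem}\label{l:nonpar}
Let $Y$ be a core-free maximal subgroup of $A$, and suppose that $Y\cap S$ is not a maximal parabolic subgroup.
\begin{itemize}
\item[(i)] Under the hypotheses of Proposition \ref{p:beta}(i), we have $k(Y)\le m$.
\item[(ii)] We have $k(Y)\le m/2$ if $A=\PGL_2(7)$, if $S=\PSL_2(q)$ with $8\le q\ne9$, and if $S=\PSL_3(q)$ or $\PSU_3(q)$ with $q\ge4$ and $|S|_3=3$.
\end{itemize}
\end{lem}

\begin{proof}
For $\ell=1$ and for $\PSL_3(q)$ we use the classical lists of maximal subgroups and \eqref{e:gal}. The closest cases of (i) are $S_4<S_5$ and $S_4<\PSL_2(7)$. In (ii) they are $A_5<\PSL_2(11)$, where $k(Y)/m=5/11$, and the stabilizer of a nonsingular point for $\PSU_3(4)$, where $k(Y)\le100$ and $m=208$. For $\PSL_3(q)$, the normalizer of a Borel subgroup has at most $2f(q^2+q-1)$ classes and has index $(q+1)(q^2+q+1)$.

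In the remaining cases we may assume that $|Y|>m$. Then $Y$ appears in the classification of large subgroups \cite{AB}. Comparing orders, we find that $|F(Y)||Y|\le m^2$, or that $Y$ is almost simple with $|Y|^{0.41}\le m$, or that $Y$ is one of the following:
\begin{itemize}
\item the stabilizer of a nondegenerate subspace or a nonsingular point, or an orthogonal subgroup of $\Sp_n(2^f)$;
\item a subgroup of type $C_2<A_3^\pm$, $G_2<B_3$, $B_3<D_4$, $B_4<F_4$ or $F_4<E_6^\pm$, where we identify $B_n$ and $C_n$ for even $q$.
\end{itemize}
In the first two cases we apply (K4) and (K5). The closest instance is $(A_5\times A_5).2^2<\Sp_4(4).2$, where (K4) gives $120$ and $m=136$. The listed subgroups have at most two components, and their index is at least of the order of $q^{2\rho-2}$. For them, \eqref{e:gal} and the bounds of \cite{FG} for the components give $k(Y)\le m$. For example, $k(Y)\le4\cdot176$ and $m=2016$ for $\mathrm{O}_6^-(4).2<\Sp_6(4).2$. For subgroups of type $C_2$ in $A_3^\pm(4)$, we have $k(Y)\le4\cdot27$ and $m\ge1008$.
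\end{proof}

Suppose that $\ell=1$ and that $Y$ is the normalizer of a Sylow $r$-subgroup $U$. If $S=\PSL_2(q)$, then $k(Y)\le q+1=m$ by (K3). For the unitary and Suzuki groups, (K3) gives $k(Y)\le|Z(U)|k(Y/Z(U))\le|U|<m$. This proves Proposition \ref{p:beta} for $\ell=1$. It also shows that $\beta(A)\le1$ if $S=\PSL_2(3^f)$ with $f\ge3$.

\subsection{Linear Groups}

Let $\SL_u(q)\le H\le\Gamma\mathrm{L}_u(q)$ with $u\ge2$. Put $H_0=H\cap\GL_u(q)$, $g=|H:H_0|$ and $e=|\GL_u(q):H_0|$. The group $H_0$ is transitive on the nontrivial characters of $\FF_q^u$, and a stabilizer is an affine group of the same kind in dimension $u-1$. So by induction
\begin{equation}\label{e:aff0}
k(\FF_q^u\rtimes H_0)\le q^u+\dots+q+1;
\end{equation}
this is clear for $u\le 1$. Applying \eqref{e:coset} to $H$ and \eqref{e:gal} to the stabilizer in $H$, we obtain
\begin{equation}\label{e:aff}
k(\FF_q^u\rtimes H)\le\frac{q^u+(g^2-1)e\,q^{u/2}}g+g\,\frac{q^u-1}{q-1}.
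\end{equation}

Now let $S=\PSL_n(q)$ with $n\ge3$. The stabilizer of a point or hyperplane in $A\cap\mathrm{P}\Gamma\mathrm{L}_n(q)$ has the above form, with $u=n-1$, $g\mid f$ and $e\mid(n,q-1)$. Its index is $m=(q^n-1)/(q-1)$. The right side of \eqref{e:aff} equals $m$ if $g=1$. It is at most $\frac32m$ in all cases except $(n,q)=(3,4)$, where it is at most $2m$.

Next let $P\le\PGL_n(q)$ be the stabilizer of a $j$-space, where $2\le j\le w=n-j$. The characters of its unipotent radical correspond to $j\times w$ matrices, and the orbits are given by the rank $s$. For $s\geq1$, the stabilizer in the Levi subgroup is an extension of
$$
(\FF_q^{s(j-s)}\rtimes\GL_{j-s}(q))\times(\FF_q^{s(w-s)}\rtimes\GL_{w-s}(q))
$$
by $\PGL_s(q)$. By \eqref{e:gal} and \eqref{e:aff0}, we have $k(\FF_q^{su}\rtimes\GL_u(q))\le q^{su+1}/(q-1)$. Hence
$$
k(P)\le\Bigl(1+\frac2q\Bigr)\Bigl(q^{n-1}+\frac{q^2}{(q-1)^2}\sum_{s=1}^jq^{s-1+s(n-2s)}\Bigr).
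$$
If $X\cap\PGL_n(q)\le P$, then \eqref{e:gal} gives $\delta(X)\le|\Out(S)|\,k(P)/m$, where $m>q^{jw}$ is the number of $j$-spaces. Note that $jw-s(n-2s)=s^2+(j-s)(w-s)$. It follows that $\delta(X)\le3$. The closest cases are $(n,q)=(4,5)$ and $(5,2)$, where the bound is less than $2.4$.

Proposition \ref{p:beta} for linear groups now follows by applying these bounds and Lemma \ref{l:nonpar} to $X\cap\mathrm{P}\Gamma\mathrm{L}_n(q)$, which has index at most $2$ in $X$.

\subsection{Other Parabolic Subgroups}

We complete the proof of Proposition \ref{p:beta} by induction on $\ell$. Let $Y$ be a maximal parabolic subgroup of $A$ with unipotent radical $U$, so that $|U|\le m$. The group $Y/U$ has components $L_1,\dots,L_t$ with $t\le3$. They are all normal, and their twisted ranks $\ell_i$ add up to $\ell-1$. Let $R/U$ be the centralizer of their product, and put $S_i=L_i/Z(L_i)$. Then $Y/R\le\prod\Aut(S_i)$, and no graph automorphisms are induced.

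We claim that $k(R)\le|U|$. This is (K1) if $R/U$ is an $r'$-group. Otherwise $r=2$, the group $S$ is twisted, and $R$ has a subgroup $R_0$ of index $2$ with $R_0/U$ central in the Levi subgroup. Put $V=U/\Phi(U)$, so $|V|\ge256$. Then $R_0/\Phi(U)$ is a Frobenius group with kernel $V$ and with complement of order between $3$ and $|V|^{1/2}$. It has at most $|V|/2$ classes, and the claim follows.

Suppose that $X\le Y/R$ contains no $S_i$. We claim that $k(X)/|Y/R:X|\le\prod(2^{\ell_i}-1)$. If some projection of $X$ does not contain $S_i$, apply \eqref{e:gal} to the kernel of that projection and use induction on the number of factors. Otherwise $X\cap\prod S_i$ is a full diagonal subgroup, since $t\le3$. Then $X$ is almost simple and $k(X)\le|S_1|\le|Y/R:X|$ by (K5). This proves the claim. So at most $|U|\prod(2^{\ell_i}-1)$ characters of $Y$ lie over characters of $R$ which are fixed by no $L_i$.

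A character of $R$ fixed by $L_i$ lies over characters of $U$ fixed by $L_i$, since $L_i$ is perfect and commutes with the solvable group $R/U$. By the Glauberman correspondence, there are at most $|C_U(x)|$ of the latter, for any semisimple $x\in L_i$. They account for at most $k(Y/U)|C_U(x)|$ characters of $Y$.

Unless $S=\PSp_4(q)$, we can choose $x$ in an anisotropic maximal torus of $L_i$ with $|U:C_U(x)|\ge q^{\rho+1}$. The class number formulas for the Levi subgroups give $k(Y/U)\le2q^{\rho+1}$. Here the closest cases are the twisted groups with $q=4$. For these, the Levi subgroup has at most $1.6q^\rho$ classes and there are four field automorphisms, except that the numbers are $1.25q^\rho$ and six for ${}^3D_4$. If $S=\PSp_4(q)$, we can take $|U:C_U(x)|=q^2$, and \eqref{e:coset} gives $k(Y/U)\le(2,q-1)q^2$.

Thus in all cases
$$
k(Y)/m\le\prod(2^{\ell_i}-1)+2t\le2^\ell-1,
$$
and $k(Y)/m\le2$ for $\Sp_4(2^f)$. This proves Proposition \ref{p:beta}.

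\section{Proof of Theorem \ref{t:constrained}}

Put $\gamma=5^{-1/3}$, and note that $3\gamma>7/4$.

\begin{prop}\label{p:key}
Let $N\lhd G$, and suppose that $A=G/N$ is almost simple, with socle $S$ of order divisible by $3$. For $K\le A$ let $G_K$ be the preimage of $K$ in $G$. If $k(G_K)\le M$ for all $3'$-subgroups $K$ of $A$, then $k(G)\le\gamma|A|_3M$.
\end{prop}

Since $A/S$ is solvable, \eqref{e:gal} allows us to assume that $A/S$ is a $3'$-group. Since $k(G)\le k(A)M$, we may also assume that $k(A)>\gamma|S|_3$.

Let $K$ be a $3'$-subgroup of $S$ with abelian preimage in the universal cover of $S$. Every $S$-invariant character of $N$ extends to $G_K$ in $|K|$ ways, so there are at most $M/|K|$ such characters. Each contributes at most $k(A)$ to $k(A,\Irr(N))$, and every other character contributes at most $\beta(A)$. So if $\beta(A)\le\beta\le k(A)$, then
\begin{equation}\label{e:crit}
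k(G)/M\le\beta+(k(A)-\beta)/|K|.
\end{equation}

\subsection{Alternating Groups, Sporadic Groups and Small Fields}

Suppose that $S$ is alternating, sporadic, of Lie type in characteristic $3$, or of Lie type over $\FF_2$ but not linear. By \cite{Atlas,FG}, the inequality $k(A)>\gamma|S|_3$ leaves only $A=S_5$, the groups with socle $\PSL_2(3^f)$, and some of the groups in Table \ref{tab:small}. The table also contains three small cases which we exclude from the later arguments.

In each row, \eqref{e:crit} gives the result with $K$ cyclic. The values of $\beta$ come from the lists of maximal subgroups in \cite{Atlas}, except in the last two rows. There we note that $k(X)$ is at most the sum, over the classes of $A$, of the numbers of fixed points on $A/X$. Nontrivial elements have fixed point ratio at most $2/3$ by \cite{LS}, so $\beta(A)\le1+\frac23k(A)$.

\begin{table}[ht]
\caption{}\label{tab:small}
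$$
\begin{array}{l|cccc}
S&|S|_3&k(A)\le&|K|&\beta\\ \hline
A_5\ \ (A=S)&3&5&5&4/5\\
\PSL_2(7)\ \ (A=S)&3&6&7&1\\
J_1&3&15&19&1\\
A_6&9&13&5&2\\
A_7,\ A_8,\ \PSL_3(4)&9&22&7&2\\
M_{11},\ M_{22},\ M_{23},\ HS&9&39&11&1\\
M_{12},\ M_{24},\ J_2,\ J_4,\ He,\ Ru,\ \PSU_3(3),\ {}^2F_4(2)',\ G_2(4)&27&64&\ge7&3\\
A_{11}&81&56&11&4\\
\Omega_8^-(2)&81&60&17&41\\
\Omega_{10}^+(2)&243&155&31&105
\end{array}
$$
\end{table}

If $S=\PSL_2(q)$ with $q=3^f\ge27$, take $K$ cyclic of order $(q+1)/2$. Then $\beta(A)\le1$ and $k(A)\le f(q+2)$, so \eqref{e:crit} applies.

\subsection{The Case $|S|_3\ge9$}

We may now assume that Proposition \ref{p:beta} applies and that the Schur multiplier of $S$ has order prime to $r$. We take for $K$ an abelian $r$-subgroup.

Suppose that $S=\PSL_2(q)$ with $q\ge7$. Applying \eqref{e:coset} to $A\cap\PGL_2(q)$, and using \cite{Atlas} for $q=16,32$, we get
\begin{equation}\label{e:l2}
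k(A)\le\tfrac12+\tfrac54q .
\end{equation}
An automorphism of $\PGL_3^\pm(q)$ which is not inner fixes at most $q+\sqrt q+2$ classes. This follows from Shintani descent and the fact that there are at most $q+3$ real classes. So for $S=\PSL_3^\pm(q)$ with $q\ge5$, \eqref{e:coset} gives
\begin{equation}\label{e:l3}
k(A)\le\tfrac94q^2,\qquad\text{and}\qquad k(A)\le k(S)\ \text{ if }|S|_3=3.
\end{equation}
For $S=\PSL_n(q)$ we use $k(A)\le|\Out(S)|(q+2)q^{n-2}$. For the other groups of small rank we use their class numbers and \eqref{e:gal}, together with $k(A)\le30$ for $\Sp_4(4)$. We obtain the following bounds.
$$
\begin{array}{l|ccc}
S&|K|&k(A)/|K|\le&\beta(A)\le\\ \hline
\PSL_2(q)&q&2&1\\
\PSL_n(q)\ (n\ge3),\ \ \PSU_n(q)\ (n=3)&q^{\lfloor n^2/4\rfloor}&9/4&3\\
\PSU_4(q),\ \PSU_5(q)&q^4,\ q^5&2&3\\
\PSp_4(q),\ G_2(q),\ {}^2F_4(q)&q^3,\ q^3,\ q^5&1&4
\end{array}
$$
In each case $k(G)/M\le21/4<9\gamma$.

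For all other groups we can take $|K|\ge q^{\rho+1}$, so $k(A)/|K|\le25$ by (K5). If $\ell\le3$, then $\beta(A)\le7$ and $|S|_3\ge81$. If $\ell\ge4$, then $\beta(A)\le2^{\ell+1}$ and $|S|_3\ge3^{\max(5,\ell)}$. Again \eqref{e:crit} applies.

\subsection{The Case $|S|_3=3$}

The remaining socles are $\PSL_2(q)$ and $\PSL_3^\pm(q)$. We show that $k(G)\le\frac74M$.

Let $S=\PSU_3(q)$. Its Schur multiplier is trivial, and we take for $K$ a torus of order $(q+1)^2$. Then $k(A)\le q^2+q+2\le|K|$ by \eqref{e:l3}, or by \cite{Atlas} if $q=4$. The normalizer of a Sylow $r$-subgroup $U$ is transitive on the $q-1$ nonlinear characters of $U$. So by (K3) it has at most $q^2+2f(q+1)$ classes. With Lemma \ref{l:nonpar}(ii) this gives $\beta(A)\le36/65$, and \eqref{e:crit} applies.

In the other cases we count more carefully. Fix an $A$-orbit on $\Irr(N)$, with stabilizer $X$. Let $n_K$ be the number of irreducible characters of $G_K$ lying over this orbit, so that $n_1=|A:X|$. It suffices to find weights $c_K\ge0$, independent of the orbit, with $\sum c_K\le7/4$ and
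\begin{equation}\label{e:weights}
k(X)\le\sum_Kc_Kn_K.
\end{equation}

If $A=S_5$, give weights $\frac1{10}$, $1$ and $\frac35$ to cyclic subgroups of orders $1$, $4$ and $5$. For cyclic $K$ we have $n_K=k(K,A/X)\geq|A:X|/|K|$. So \eqref{e:weights} holds if $\delta(X)\le0.47$. The other subgroups are $S_5$, $A_5$, $S_4$, $5{:}4$ and $S_3\times S_2$. They have $7,5,5,5,6$ classes, and the right side of \eqref{e:weights} is $7.1$, $8.2$, $6.1$, $13.2$, $6.2$.

Let $S=\PSL_2(q)$ with $q\ge7$ and $A\ne\PSL_2(7)$. Let $K$ be a Sylow $r$-subgroup of $S$, and take $c_1=\frac12$, $c_K=\frac54$. If $S\le X$, then $n_K=q|A:X|$, and \eqref{e:weights} follows from \eqref{e:l2}. Otherwise we may assume that $\delta(X)>\frac12$, and so that $X\le N_A(K)$ by Lemma \ref{l:nonpar}. By (K3), we have $KX=N_A(K)$ and $X$ is not a complement to $K$. So $X=N_A(K)$. As $q\ne4,9$, there is no nontrivial $X$-invariant alternating bicharacter of $K$. Hence a character of $N$ with stabilizer $X$ extends to $G_K$, and $n_K\ge q\ge k(X)$.

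Finally let $S=\PSL_3(q)$ with $q\ge5$. Here $q\equiv-1\pmod3$, so $f$ is odd. Let $K_1,K_2$ be the unipotent radicals of the two maximal parabolic subgroups, and take $c_1=\frac12$, $c_{K_i}=\frac58$. If $S\le X$, we use $k(A)\le q^2+q\le\frac54q^2$. Otherwise we may assume that $\delta(X)>\frac12$, and so that $X\le Y=N_A(K_i)$. Put $m=q^2+q+1$. In \eqref{e:aff} we now have $g=1$ or $g\ge5$, and so $k(Y)\le m$.

If $K_iX$ does not contain $\SL_2(q)$, we enlarge it by the group $Z$ of scalars. The rank one case then gives $\delta(X)\le k(K_iZ)/m=2q/m<\frac12$. If $K_i\SL_2(q)\le K_iX<Y$, then \eqref{e:aff} gives $\delta(X)\le\frac12$, because $|Y:K_iX|\ge\max(2,e)$. If $X$ is a complement to $K_i$ in $Y$, then $\delta(X)\le q^{-2}$. So $X=Y$. As before $n_{K_i}\ge q^2$, and $k(X)\le m\le\frac12m+\frac58q^2$. This proves Proposition \ref{p:key}.

\subsection{Conclusion}

Let $G$ be a minimal counterexample to Theorem \ref{t:constrained}. Every subgroup containing $O_3(G)$ satisfies the hypothesis. By (K1), $G$ has a nonabelian chief factor of order divisible by $3$. Its centralizer $C$ contains $O_3(G)$, and $G/C$ has socle $S_1\times\dots\times S_n$ with the $S_i$ simple. Let $G_0$ be the kernel of the action on these factors.

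Let $C\le H\le G_0$ with $S_1\cdots S_i\le H/C$, and assume that $H\ne G$ if $i=0$. We claim that $k(H)\le\gamma^i|H|_3$. For $i=0$ this holds by minimality. For $i>0$, apply Proposition \ref{p:key} to the image $A$ of $H$ in $\Aut(S_i)$. By induction we may take $M=\gamma^{i-1}|H|_3/|A|_3$, and the claim follows. Now (K2) gives
$$
k(G)\le k(G/G_0)k(G_0)\le5^{n/3}\gamma^n|G_0|_3\le|G|_3 .
$$
This contradiction proves Theorem \ref{t:constrained}.

\section{Blocks of Alternating and Sporadic Groups}

We begin with three general lemmas. All blocks are $3$-blocks, over a sufficiently large complete discrete valuation ring $\cO$ with algebraically closed residue field $\Bbbk$. We write $\cF_b$ for the fusion system of a block $b$ and $(Q,b_Q)$ for its Brauer pairs. Our terminology for fusion systems is that of \cite{AKO}.

\begin{lem}\label{l:ks}
Let $N\lhd G$ and let $B$ be a block of $G$ covering the block $b$ of $N$. For a suitable choice of maximal Brauer pairs, $O_3(\cF_b)$ is normal in $\cF_B$. If $G/N$ is a $3'$-group, then $O^{3'}(\cF_b)=O^{3'}(\cF_B)$.
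\end{lem}

\begin{proof}
We may assume that $b$ is $G$-stable. By \cite[\S3]{KS}, both systems lie in a saturated system $\widehat\cF$, defined by the action of $G$ on the Brauer pairs of $b$, and $\cF_b$ is weakly normal in $\widehat\cF$. The terms of the upper central series of $O_3(\cF_b)$ are strongly closed in $\cF_b$ and invariant under $\Aut(\cF_b)$. So they are strongly closed in $\widehat\cF$, and hence in $\cF_B$. The first assertion follows from \cite[I.4.6]{AKO}.

For the second, let $Q$ be centric. The group $N_N(Q,b_Q)$ acts on the blocks of $C_G(Q,b_Q)$ covering $b_Q$ by multiplication with linear characters of the $3'$-group $C_G(Q,b_Q)/C_N(Q)$. So both systems contain $O^{3'}(\Aut_{\widehat\cF}(Q))$, and both have index prime to $3$ in $\widehat\cF$.
\end{proof}

The next two lemmas rest on Dade's theory of block extensions \cite{Da}; see also \cite{Mu}.

\begin{lem}\label{l:dade}
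Let $N\lhd G$ and let $b$ be a $G$-stable block of $N$. Let $H$ be the group of elements of $G$ inducing inner automorphisms of $\cO Nb$. Let $b'$ be a block of $H$ covering $b$, with defect group $D'$.
\begin{itemize}
\item[(i)] There is a unique block of $G$ covering $b'$.
\item[(ii)] There is a block $b''$ of some finite group, with defect groups of order at most $|D'N/N|$, such that at most $k(b'')$ characters of $b'$ lie over each $\chi\in\Irr(b)$.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) is due to Dade; see \cite[Theorem 3.5]{Mu}.

Let $Z=Z(\cO Nb)$ and let $\cC$ be the centralizer of $N$ in $\cO Hb$. If $h\in H$ acts on $\cO Nb$ as the unit $u_h$, then $u_h^{-1}h\in\cC$. These elements, one for each coset of $N$, form a basis of $\cC$ over the central local subring $Z$. Moreover $\cO Hb=\cO Nb\otimes_Z\cC$. Thus $b'$ is a block of $\cC$, and $\cC/J(Z)\cC$ is a twisted group algebra of $H/N$ over $\Bbbk$.

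If an idempotent $e\in\cC$ is central modulo $J(Z)\cC$, then $e\cC(1-e)=(1-e)\cC e=0$ by Nakayama's lemma. So the image $b''$ of $b'$ is a block, which we view as a block of a central $3'$-extension of $H/N$. Since $b'$ is a relative trace from $D'N$, the defect groups of $b''$ have order at most $|D'N/N|$. Finally, make $\cO$ a $Z$-algebra by the central character of $\chi$. The number of characters of $b'$ over $\chi$ is the rank of the center of $b'\cC\otimes_Z\cO$. This is at most the dimension of the center of its reduction, which is $k(b'')$.
\end{proof}

\begin{lem}\label{l:local}
Let $b$ be a block of a finite group $L$, with defect group $D$ and fusion system $\cF$. Put $\cF_0=O^{3'}(\cF)$ and $\Gamma=\Aut_\cF(D)/\Aut_{\cF_0}(D)$. Every $3'$-subgroup $X$ of $\Lambda(b)$ has a normal subgroup $X_0$ such that $X_0$ embeds in $\Hom(\Gamma,\Bbbk^\times)$ and $X/X_0$ embeds in $\Out(\cF)=\Aut(\cF)/\Aut_\cF(D)$.
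\end{lem}

\begin{proof}
The Frattini argument gives a map $\Aut(L)_b\to\Out(\cF)$ with kernel $\Inn(L)C$, where $C$ consists of the automorphisms centralizing $D$ and fixing $b_D$. Let $\sigma\in C$. The canonical Brauer character of $b_D$ extends to $C_L(D)\langle\sigma\rangle$. An element $n\in N_L(D,b_D)$ multiplies such an extension by a linear character of $\langle\sigma\rangle$, whose value at $\sigma$ we denote by $\omega(\sigma,n)$. By \cite[Corollary 12.6]{Da} (see \cite[Theorem 3.13]{Mu}), $\omega$ is a pairing $C\times\Aut_\cF(D)\to\Bbbk^\times$. Its left kernel and $\Inn(L)$ generate the group of automorphisms which are inner on $b$.

It remains to see that $\omega$ is trivial on $\Aut_{\cF_0}(D)$. We may assume that $\sigma$ is a $3'$-element. By Lemma \ref{l:ks}, the fusion system of a block of $L\rtimes\langle\sigma\rangle$ covering $b$ contains $\cF_0$. So $\Aut_{\cF_0}(D)$ fixes an extension, as required.
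\end{proof}

We now start the proof of Theorem \ref{t:qs}. The hypotheses imply that $O_3(L)=1$ and that $D$ is nonabelian. Put $S=L/Z(L)$. In this section it is enough to use $k(X)\le|\Out(S)|_{3'}$.

If $S$ is alternating, then $b$ has weight $w\ge3$, so $|D|\ge3^{w+1}$ and $|\Out(S)|=2$. The formulas of \cite{Ol1,Ol2} give $k(b)\le3^w$, also for faithful blocks of the double cover. So the theorem holds.

Let $S$ be of Lie type in characteristic $3$. Then $D$ is a Sylow subgroup. It is normal in $\cF$ if the twisted rank is $1$. Otherwise $k(b)\le k(S)$, and $k(S)|\Out(S)|_{3'}\le|S|_3$ by \cite{FG}. The closest case is $\PSL_3(3)$, where this reads $24\le27$.

If $S=G_2(q)$ with $3\nmid q$, then a nonabelian defect group is a Sylow subgroup, and its center is normal in the fusion system of $S$ (see \cite{OR}). So this case does not arise.

For the sporadic groups, the Tits group and the other exceptional covers, the character tables \cite{Atlas} show that $k(b)|\Out(S)|_{3'}\le|D|$ whenever $D$ is nonabelian. The closest cases have $|D|=27$, $k(b)=13$ and $|\Out(S)|=2$.

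\section{Blocks of Groups of Lie type in characteristic $r\ne3$}

\subsection{Unipotent Blocks of Classical Groups}

Let $c$ be a unipotent block of a quasi-simple classical group over $\FF_q$, taken modulo the $3$-part of its center. Suppose that $c$ has defect group $D\neq1$ and that $O_3(\cF_c)=1$. Put $3^a=(q^2-1)_3$. By \cite{FS1,FS2,CE}, $D$ is an extension of a characteristic self-centralizing abelian subgroup $R$ by a Sylow subgroup of the relative Weyl group $W=\Aut_{\cF_c}(R)$. There are three types.
\begin{itemize}
\item[(A)] The block $c$ is the principal block of $\PSL_m^\epsilon(q)$, where $3\mid q-\epsilon$ and $m\ge3$, with $a\ge2$ if $m=3$. Here $W=S_m$ and $|D|=3^{a(m-1)}(m!)_3/(m,3^a)$.
\item[(B)] The block $c$ has weight $w\ge3$, and $W=W(B_w)$. Here $|D|=3^{aw}(w!)_3$.
\item[(D)] The block $c$ is the principal block of $\Omega_{2w}^\pm(q)$ with $w\geq4$, and $W=W(D_w)$. Again $|D|=3^{aw}(w!)_3$.
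\end{itemize}

\begin{lem}\label{l:unip}
The system $\cF_0=O^{3'}(\cF_c)$ is simple, and $3'$-subgroups of $\Out(\cF_0)$ have order at most $2$. Every $3'$-subgroup $Y$ of $\Lambda(c)$ satisfies $|Y|\le2$ and $k(Y,\Irr(c))\le\frac{23}{81}|D|$.
\end{lem}

\begin{proof}
In type (B), $\cF_c$ is the fusion system of the isometry group of $[V,D]$, where $V$ is the natural module. By \cite{BMO} it is the fusion system of $\Sp_{2w}(q)$. By \cite[Proposition 4.5]{OR}, $\cF_0$ is simple. It equals $\cF_c$ in types (A) and (D), and in type (B) it has index $2$ and induces $W(D_w)$ on $R$. A $3'$-subgroup of $\Out(\cF_0)$ embeds in $N_{\Aut(R)}(W_0)/W_0$, where $W_0$ is $S_m$ or $W(D_w)$. Its order is therefore at most $2$, with $-1$ or a graph automorphism giving the nontrivial element. By Lemma \ref{l:local}, $|Y|\le2$. In types (A) and (D), a nontrivial $Y$ is conjugate to the subgroup generated by a graph automorphism.

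In type (B) we claim that $Y=1$. Here $\Out(\cF_c)$ is a $3$-group, so we need only show that the pairing $\omega$ is trivial. The canonical character of $c_D$ is inflated from a unipotent character of the classical group on $C_V(D)$. This extends to its stabilizer in the automorphism group of that group \cite[Theorem 2.4]{Ma2}. So the canonical character extends to the stabilizer of $(D,c_D)$ in the extension by $\sigma$, and $\omega=1$.

The characters of $c$ correspond to pairs consisting of a $3$-element of the dual group and a suitable unipotent character of its centralizer. Let $P(x)$ be the generating function for partitions, and put
$$
\sum_n\mu_nx^n=P(x)^{3^a}\prod_{i\ge1}P(x^{3^i})^{2\cdot3^{a-1}},\qquad
\sum_n\nu_nx^n=P(x)^{(3^a+3)/2}\prod_{i\ge1}P(x^{3^i})^{3^{a-1}}.
$$
Then the principal block of $\GL_m^\epsilon(q)$ has $\mu_m$ characters. A block of type (B) has $\nu_w$ characters, and so does the principal block of the full orthogonal group in type (D); compare \cite{Ol1}. Both $\mu_n$ and $\nu_n$ are polynomials in $3^a$ of degree $n$ with nonnegative coefficients, so $\mu_n/3^{an}$ and $\nu_n/3^{an}$ decrease with $a$. For $a=1$, evaluation at $x=\frac12$ gives $\nu_n\le\mu_n\le57\cdot2^n$, and the first values are
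$$
\begin{array}{c|cccccc}
n&3&4&5&6&7&8\\ \hline
\mu_n&24&57&126&270&546&1071\\
\nu_n&23&54&117&245&486&936
\end{array}
$$
This settles type (B), and also type (D) with $Y\ne1$. In type (D) we have $k(c)\le2\nu_w$, which suffices unless $a=1$ and $w=4,5$. In these cases $k(c)=42,\ 81$ and $|D|=243,\ 729$.

Now consider type (A). By Clifford theory, the principal block of $\SL_m^\epsilon(q)$ has
$$
3^{-a}\Bigl(\mu_m+\sum_{1<3^j\mid(m,3^a)}8\cdot9^{j-1}\mu_{m/3^j}\Bigr)
$$
characters. For $m=3$ we use instead the exact value $k(c)=(3^{2a-1}+3^{a+1}+24)/6$. It follows that $2k(c)\le\frac{23}{81}|D|$, except possibly when $(m,a)$ is $(3,2)$, $(4,1)$, $(5,1)$ or $(6,1)$. In these cases $k(c)=13,\ 19,\ 42,\ 40$ and $|D|=81,\ 81,\ 243,\ 729$. So the last case is also settled. In the first three, the graph automorphism fixes at most $11$, exactly $5$ and exactly $12$ characters. Hence $k(Y,\Irr(c))$ is at most $23,\ 23,\ 42$ respectively.
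\end{proof}

\subsection{Classical Types}

We may assume that $L=G/Z$, where $G=\bG^F$ with $\bG$ simple and simply connected, and $Z=O_3(G)$. We postpone the groups ${}^2F_4(q)$. Let $b$ lie in the series $\cE_3(G,s)$, where $s\in\bG^{*F}$ is a semisimple $3'$-element. Let $\bL$ be dual to the smallest Levi subgroup containing $C_{\bG^*}(s)$. By \cite[Theorem 7.7]{BDR}, $b$ has the same number of characters and the same fusion system as a quasi-isolated block of $\bL^F/Z$.

In this subsection we assume that all components of $\bL$ are classical and that none is of type ${}^3D_4$. Let $\bH$ be dual to $C^\circ_{\bG^*}(s)$. We use Enguehard's Jordan decomposition of blocks \cite[Theorem 1.4]{E2}, applied to $\bL$. It gives a finite group $H$, a normal subgroup $H^\circ=\bH^F/Z$, and a block $c$ of $H$ such that
$$
k(b)=k(c)\quad\text{and}\quad\cF\cong\cF_c.
$$
The block $c$ covers a block of $H^\circ$ which is unipotent up to a linear character. The quotient $H/H^\circ$ embeds in the component group of $C_{\bG^*}(s)$. So it is a $3'$-group which is cyclic or of order $4$.

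The passage to the quotient by $Z$ needs comment only if $\bG$ has type $A$ or $E_6$. If $\bH$ is a Levi subgroup, the correspondence is given by the equivalence of \cite{BDR}, which commutes with $Z$. Otherwise $\bL$ has type $D_4$ or $D_5$, and $Z$ is a direct factor on both sides.

Since $O_3(\cF)=1$, we have $Z(\bH)^F_3=Z$. Let $N$ be the image of $O^{r'}(\bH^F)$ in $H$. We claim that $H/N$ is a $3'$-group. The fundamental group of $[\bH,\bH]$ has order prime to $3$, so this is clear if $Z^\circ(\bH)^F_3=1$. In type $E_6$ the only other possibility is that $Z^\circ(\bH)^F_3=Z$, and then $Z\cap[\bH,\bH]=1$, which gives the claim. In type $A$ with $Z\ne1$, the group $\bH^F$ consists of the elements of determinant $1$ in $\prod_{i=1}^u\GL_{m_i}((\epsilon q)^{d_i})$. Comparing the orders of the centers, we find that one of the following holds:
\begin{itemize}
\item $u=1$, and either $3\nmid d_1$ or $(d_1m_1)_3$ divides $q-\epsilon$;
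\item $u=2$, $3\nmid d_1d_2m_1m_2$ and $|Z|=(q-\epsilon)_3$.
\end{itemize}
In each case $Z$ covers the Sylow $3$-subgroup of $\bH^F/[\bH,\bH]^F$, and the claim follows.

Let $c^1$ be a block of $N$ covered by $c$. It is a product of unipotent blocks of classical groups. Let $c_1,\dots,c_t$ be those of positive defect, with defect groups $D_i$, so that $|D|=\prod|D_i|$. By Lemma \ref{l:ks}, each $c_i$ satisfies the hypotheses of Lemma \ref{l:unip}, and $\cF_0=O^{3'}(\cF)$ is the direct product of the simple systems $O^{3'}(\cF_{c_i})$. Put $\kappa_i=\frac{23}{81}|D_i|\ge23$ and $\kappa=\prod\kappa_i$.

We first bound $k(b)$. Restriction identifies the unipotent block of $H^\circ$ with $c^1$ (see \cite[Chapter 17]{CE}), so $H^\circ$ acts on $c^1$ by inner automorphisms. By Lemma \ref{l:dade} and Fong--Reynolds reduction,
$$
k(b)\le k(Y,\Omega),\qquad\text{where }\ \Omega=\prod\Irr(c_i)
$$
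and $Y\le\Lambda(c^1)$ is a section of $H/H^\circ$. Let $Y_0$ be the kernel of the action of $Y$ on the $t$ factors, and put $P_Y=Y/Y_0$. Then $Y_0$ embeds in $\prod\Lambda(c_i)$, so it is an elementary abelian $2$-group. Applying Lemma \ref{l:unip} and \eqref{e:gal} to one factor at a time gives $k(Y_0,\Omega)\le\kappa$. Two elements of $Y$ which generate a group with $o$ orbits on the factors have at most $23^{o-t}\kappa$ common fixed points on $\Omega$. Hence
\begin{equation}\label{e:kb}
|P_Y|\,k(b)\le\kappa\Bigl(1+|Y_0|\sum_{(1,1)\ne(x,y)\in P_Y^2}23^{o(x,y)-t}\Bigr)\le1.7\,\kappa .
\end{equation}
To see the last inequality, suppose first that $Y$ is cyclic. Then $|Y_0|\le2$. A subgroup of $P_Y$ of order $d=\prod p^{e_p}$ has $t-o\ge\sum(p^{e_p}-1)$ and at most $d^2$ generating pairs. So the sum is less than $0.18$. If $Y$ is a four group, then the second term in the parentheses is at most $15/23$. In particular $k(b)\le\kappa$, whether or not $P_Y=1$.

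Now we bound $k(X)$, using the notation of Lemma \ref{l:local}. We have $X/X_0\cong\widetilde\Gamma/\Gamma$ for some $3'$-subgroup $\widetilde\Gamma$ of $\Out(\cF_0)$. This group permutes the $t$ simple factors, with kernel of order at most $2^t$. Let $P$ and $P_\Gamma$ be the permutation groups induced by $\widetilde\Gamma$ and $\Gamma$. Then $P_\Gamma\le P_Y$, and
$$
k(X)\le|\Gamma|\,k(\widetilde\Gamma/\Gamma)\le2^t|P_\Gamma|\,k(P/P_\Gamma).
$$
If $P_\Gamma=1$, we use $k(P)\le5^{t/3}$. Otherwise $k(P/P_\Gamma)\le5^{(t-1)/3}$, by (K2) if $t\ge4$ and because $P=P_\Gamma$ if $t\le3$. We then use \eqref{e:kb} and $1.7<5^{1/3}$. In both cases
$$
k(b)k(X)\le2^t5^{t/3}\kappa=\Bigl(\frac{46\cdot5^{1/3}}{81}\Bigr)^t|D|<|D| .
$$

\subsection{Exceptional Types}

If $L={}^2F_4(q)$ with $q\geq 8$, then $b$ is the principal block \cite{Ma1}. The group $D$ is $2$-generated, of order $3^{2a+1}$ where $3^a=(q+1)_3$. As $\Out(L)$ has odd order, Lemma \ref{l:local} gives $X=1$. Counting Lusztig series, we get $k(b)\le21+3(3^{2a}-1)/8\le|D|$.

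It remains to treat the case where $\bL$ has a component of exceptional type or of type ${}^3D_4$. Any other component has type $A_1$ or $A_2$, and its block has defect zero by Lemma \ref{l:ks}. The quasi-isolated $3$-blocks and their defect groups are determined in \cite{E1,KM}. We use the notation for $q\equiv1\pmod3$; the other case is obtained by Ennola duality. Put $3^a=(q-1)_3$.

The block $b$ is labelled by a cuspidal pair $(\bM,\lambda)$. The group $D$ is an extension of $R=Z(\bM)^F_3/Z$ by a Sylow subgroup of the relative Weyl group $W=\Aut_\cF(R)$. Again $R$ is self-centralizing and characteristic in $D$.

Two observations shorten the list. First, $s$ does not have centralizer $\Phi_1.E_6(q).2$ in $E_7$, since \cite[Theorem 7.7]{BDR} would then give $O_3(\cF)\ne1$.

Secondly, suppose that $|D:R|=3$ and that $R=R_1\times R_2$ with $W$-invariant factors, where $1\ne R_2\le Z(D)$. Let $Q\ne R$ be essential. By \cite[Lemmas 2.2 and 2.3]{COS}, $O^{3'}(\Aut_\cF(Q))$ centralizes either $Z(D)$ or the unique invariant complement to $Z(D)\cap D'$ in $Z(D)$. So it centralizes $R_2$. The Frattini argument and Alperin's fusion theorem now give $R_2\lhd\cF$, a contradiction. This excludes the centralizers of types
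$$
C_3A_1,\quad A_3A_1,\quad {}^2A_5A_1,\quad A_3(q^2)A_1,\quad {}^2D_5\,{}^2A_3,\quad {}^2A_7A_1
$$
and all forms of $D_4A_1^2$. It also excludes the blocks for $E_7A_1$ and $D_5A_3$ in which $\lambda$ corresponds to the cuspidal character $D_4[1]$.

The remaining blocks with nonabelian defect groups are listed in Table \ref{tab:exc}. In the first four rows $\lambda$ corresponds to the trivial character of a torus, and in the others it corresponds to $D_4[1]$. It suffices to justify the last two columns.

\begin{table}[ht]
\caption{}\label{tab:exc}
$$
\begin{array}{c|l|c|cc}
&\text{type of }C_{\bG^*}(s)&W&k(b)/|D|\le&|X|\le\\ \hline
1&{}^3D_4&G_2&1/4&4\\
2&B_4,\ {}^2A_7&B_4&1/2&2\\
3&F_4,\ {}^2E_6&F_4&1/8&8\\
4&E_6,\ E_7,\ E_8,\ E_7A_1,\ D_8,\ D_6A_1,&W(C_{\bG^*}(s))&1/8&8\\
&D_5A_3,\ A_7,\ A_7A_1,\ A_5A_1,\ A_4^2,\ A_3^2A_1&&&\\ \hline
5&E_6\quad(a\ge2)&A_2&1/4&4\\
6&E_7&B_3&1/2&2\\
7&D_8&B_4&1/2&2\\
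8&E_8&F_4&1/4&4
\end{array}
$$
\end{table}

We begin with $X$. It is cyclic unless $\bG$ has type $E_6$ or $E_7$, and then it is the product of a cyclic group and a group of order at most $2$. It is cyclic in row 6, because diagonal automorphisms of order $2$ are inner on unipotent blocks. In $E_7$, each of the centralizers ${}^2A_7(q).2$ and $\Phi_2.{}^2E_6(q).2$ gives two blocks with the stated $W$. These are interchanged by the diagonal automorphism, so $X$ is cyclic for them too.

The group $\Gamma$ is a quotient of $W$, which is generated by involutions. So $X_0$ has exponent at most $2$. Also $X/X_0$ embeds in $N_{\Aut(R)}(W)/W$. The $3'$-elements of this group are trivial if $W=W(B_w)$. They have order at most $2$ in the other cases, except that order $4$ is possible for $A_4^2$ and $A_3^2A_1$ when $\bG$ has type $E_8$. Finally, in rows 1 and 5 the group $D$ is $2$-generated with a characteristic maximal subgroup. So $3'$-subgroups of $\Out(D)$ have order at most $4$, and hence $|X|\le4$. This gives the last column.

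In rows 1--4 we bound $k(b)$ by the number of characters in $\cE_3(G,s)$ which are trivial on $Z$, halved in the two cases where blocks are interchanged. (If $\bL$ has a second component, we fix its character of defect zero.) By Jordan decomposition, this is a count of pairs $(y,\psi)$, where $y$ is a $3$-element of $C_{\bG^*}(s)^F$ and $\psi$ is a unipotent character of the centralizer of $sy$. For classical factors it is given by the generating functions above, summed over the possible cores. In each case its ratio to $|D|$ is largest for $a=1$. The ratios are then $19/81$ in row 1, $63/243$ and $57/243$ in row 2, and $76/729$ and $66/729$ in row 3. For example, the six classes of $3$-elements of $F_4(q)$ contribute $37+12+12+9+3+3$. The largest ratio in row 4 is at most $2(19/81)^2$, and comes from $A_3^2A_1.2$.

In row 7, the characters corresponding to the principal block of $D_8(q)$ have defect at least $4a+2$, while $b$ has defect $4a+1$. So $k(b)\le\nu_4\le\frac{54}{243}|D|$.

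In rows 5, 6 and 8, the pairs $(y,\psi)$ with $\psi$ in the principal block give characters in the principal block of $G$ \cite[Theorem B]{E1}. Of the other pairs, $k(R\rtimes W)$ have $\psi$ in a Harish-Chandra series of $D_4[1]$. The rest have $\psi$ in a series of ${}^3D_4[-1]$ or $E_7[\pm\xi]$, or are cuspidal unipotent characters of $E_8(q)$. The resulting bounds for $k(b)/|D|$ are largest for the least allowed value of $a$, where they are $19/81$, $25/81$ and $79/729$ respectively. This completes the proof of Theorem \ref{t:qs}.

\section{Proof of Theorem \ref{t:main}}

The main result of \cite{OA} states that, for every block of every finite group, the number of irreducible Brauer characters equals the number of conjugacy classes of weights. We need the following consequence.

\begin{lem}\label{l:awc}
Let $B$ be a block of $G$ with defect group $D$ and fusion system $\cF$, and let $Q\lhd\cF$. Then $B_Q$, as a block of $N_G(Q,B_Q)$, has defect group $D$ and has $k(B)$ irreducible characters.
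\end{lem}

\begin{proof}
Both blocks have fusion system $\cF$. Given the weight conjecture, the number of characters in a block is determined by its fusion system and its K\"ulshammer--Puig classes $\alpha_R$, for $R$ centric \cite[Proposition 4.5]{KLLS}. If $Q\le R$, then $N_G(R,B_R)\le N_G(Q,B_Q)$, so the two blocks have the same class $\alpha_R$. For general centric $R$, the stabilizer of $R$ in $\Aut_\cF(RQ)$ maps onto $\Aut_\cF(R)$, and the kernel is a $3$-group. As the classes form a compatible family, $\alpha_{RQ}$ determines $\alpha_R$.
\end{proof}

Let $(G,B)$ be a counterexample to Theorem \ref{t:main} with $|D|$ minimal and, subject to this, with $|G:O_{3'}(Z(G))|$ minimal. By the reductions of Fong and K\"ulshammer--Puig (see \cite[Proposition 6.1]{EL} and its proof), $B$ covers a unique block of each normal subgroup. Moreover, if that block is nilpotent, then the subgroup lies in $Z(G)O_3(G)$. In particular $O_{3'}(G)$ is central.

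Let $E=L_1\cdots L_n$ be the product of the components of $G$. If $E=1$, then $B$ has maximal defect and $k(B)\le k(G/O_{3'}(G))\le|G|_3$ by Theorem \ref{t:constrained}. So $n\ge1$. Let $b$ be the block of $E$ covered by $B$, and put $Z=O_3(E)$. By Lemmas \ref{l:ks} and \ref{l:awc} and minimality, $O_3(\cF_b)$ is normal in $G$, so it equals $Z$.

Let $b_i$ be the block of $L_i$ covered by $b$. Let $\bar b_i$ be the corresponding block of $L_i/O_3(L_i)$, with defect group $\bar D_i$. Then $O_3(\cF_{\bar b_i})=1$, and $\bar D_i\ne1$ since $b_i$ is not nilpotent. So Theorem \ref{t:qs} applies to $\bar b_i$. Put $k_i=k(\bar b_i)$. We have $k_i\ge3$, since the number of characters of height zero in $\bar b_i$ is divisible by $3$ \cite{La}.

Let $H$ be the group of elements of $G$ inducing inner automorphisms of $\cO Eb$. It fixes each character of $b$, so it normalizes each $L_i$ and centralizes $Z$. Let $b'$ be the block of $H$ covered by $B$, with defect group $D'$, and put $M=|D'E/E|$. By Lemma \ref{l:dade}(i),
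\begin{equation}\label{e:D}
|D|=M\,|Z|\,|G:H|_3\prod|\bar D_i| .
\end{equation}
Since $M<|D|$, Lemma \ref{l:dade}(ii) and minimality show that at most $M$ characters of $b'$ lie over each character of $b$. Hence
\begin{equation}\label{e:kB}
k(B)\le k(G/H,\Irr(b'))\le M\,k(G/H,\Irr(b)).
\end{equation}

Let $G_0$ be the kernel of the action of $G$ on the components, and put $K=G_0/H$ and $T=G/G_0\le S_n$. At most $k_i$ characters of $b_i$ lie over a given character of $O_3(L_i)$; this follows by comparing centers, as in the proof of Lemma \ref{l:dade}. Suppose that $g,h\in G/H$ have images $x,y\in T$, and that $\langle x,y\rangle$ has $o(x,y)$ orbits. A character of $b$ fixed by $g$ and $h$ is determined by its central character on $Z$ and by its constituent on one component from each orbit. So
$$
|\Irr(b)^{\langle g,h\rangle}|\le|\Irr(Z)^{\langle g,h\rangle}|\;3^{o(x,y)-n}\prod k_i .
$$
Apply \eqref{e:pairs} in the stabilizer of each character of $Z$. This shows that the sum of $|\Irr(Z)^{\langle g,h\rangle}|$ over the commuting pairs $(g,h)$ lying above $(x,y)$ is at most $|K|\,k(Z\rtimes K)$. Also, by Theorem \ref{t:constrained},
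$$
\frac1{|T|}\sum_{xy=yx}3^{o(x,y)}=k(C_3\wr T)\le3^n|T|_3 .
$$
Therefore
\begin{equation}\label{e:wreath}
k(G/H,\Irr(b))\le|T|_3\,k(Z\rtimes K)\prod k_i .
\end{equation}

The group $K$ is solvable, since $EC_G(E)\le H$. Let $J$ be the image in $K$ of the kernel of $G_0\to\prod\Lambda(\bar b_i)$. We claim that $C_J(Z)$ is a $3$-group. Let $\sigma$ be a $3'$-element of that kernel which centralizes $Z$. By Lemma \ref{l:dade} and its proof, $\sigma$ is inner on $b$ if and only if $b$ is covered by $|\langle\sigma\rangle|$ blocks of $E\rtimes\langle\sigma\rangle$. The number of such blocks does not change when we factor out the central $3$-subgroup $Z$. So $\sigma\in H$, and the claim follows.

By (K1), we now have $k(Z\rtimes J)\le|Z||J|_3$. A Hall $3'$-subgroup of $K/J$ is a quotient of a $3'$-subgroup of $\prod\Lambda(\bar b_i)$. So by \eqref{e:gal} there are $3'$-subgroups $X_i\le\Lambda(\bar b_i)$ with
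$$
k(Z\rtimes K)\le|Z|\,|K|_3\prod k(X_i).
$$
Combining this with \eqref{e:kB}, \eqref{e:wreath}, Theorem \ref{t:qs} and \eqref{e:D}, we obtain
$$
k(B)\le M\,|Z|\,|G:H|_3\prod k_i\,k(X_i)\le M\,|Z|\,|G:H|_3\prod|\bar D_i|=|D| .
$$
This contradiction completes the proof of Theorem \ref{t:main}.

Finally, by Brauer's extended first main theorem, $G$ has at most $k(PC_G(P)/P)\le|PC_G(P):P|$ blocks with defect group $P$. Each of them contains at most $|P|$ irreducible characters, and Corollary \ref{c:cent} follows.

\end{document}
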